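\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Loc}{\mathsf{loc}}
\DeclareMathOperator{\thick}{\mathsf{thick}}
\newcommand{\Spech}{\Spec^{\mathrm{h}}}
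\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oO}{\overline{\mathcal{O}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\kp}{\kappa(\p)}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Telescope conjecture for modules over complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    Let $\cD(\MU)$ be the derived category of modules over the complex cobordism spectrum. We prove that it satisfies the telescope conjecture: each of its smashing subcategories is generated by compact objects. These subcategories are classified by the Thomason subsets of the homogeneous spectrum of the Lazard ring. The result holds for every $\bE_4$-ring whose homotopy is a polynomial ring over a subring of $\bQ$ on sufficiently sparse generators of positive even degree, including the Brown--Peterson spectrum, and it extends to periodic complex cobordism.
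\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
In a compactly generated triangulated category, any set of compact objects generates a smashing subcategory. The telescope conjecture predicts that there are no other smashing subcategories. It goes back to the work of Bousfield and Ravenel on spectra \cite{Bou, Rav}, and was placed in an axiomatic setting in \cite{HPS}. For spectra it is false, by a theorem of Burklund, Hahn, Levy and Schlank \cite{BHLS}. For the modules over a given ring or ring spectrum, the answer depends on the ring. Neeman \cite{Nee} proved the conjecture for commutative noetherian rings, Keller \cite{Kel} found a non-noetherian counterexample, and Dell'Ambrogio and Stanley \cite{DS} proved it for commutative ring spectra whose homotopy ring is even, regular and noetherian.

The most prominent ring spectrum lying between the sphere and these noetherian examples is the complex cobordism spectrum $\MU$, whose homotopy is the Lazard ring $\bZ[x_1,x_2,\ldots]$ with $|x_i|=2i$. The chromatic localizations $L_n$ are known to agree with their finite versions $L_n^f$ on $p$-local $\MU$-modules (see \cite{Hov}), so the counterexamples of \cite{BHLS} disappear over $\MU$. This, however, only concerns localizations which come from the sphere, and $\cD(\MU)$ has many more: there is one for each finitely generated homogeneous ideal, whether or not it is invariant. To our knowledge, the conjecture itself has remained open for $\cD(\MU)$. The purpose of this paper is to prove it.

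In the noetherian case the conjecture is usually derived from a classification of all localizing subcategories, as in \cite{Nee, BIK, DS}. This route is closed here, because some non-zero $\MU$-modules are invisible to every residue field (Example~\ref{Invisible}; see \cite{BGS} for polynomial rings). For ordinary non-noetherian rings there are positive results of Dwyer and Palmieri \cite{DP} and of Bazzoni and {\v S}{\v t}ov{\'i}{\v c}ek \cite{BS}, and the work closest to ours is that of Hrbek \cite{Hrb}, which builds on \cite{HHZ}. His method has two steps. A separation property of the adic topology leads from a residue field to its local ring, and a stalk-locality principle leads from the local rings to the whole category. We adapt the first step in Section~\ref{Sec2}. The second is proved in \cite{Hrb} for derived categories of schemes, which does not cover $\cD(\MU)$, and it is the main difficulty. Indeed, the open subsets of the spectrum of the Lazard ring have unbounded cohomological dimension, so a homotopy class which vanishes locally might have infinite descent filtration without being zero. We overcome this by the following uniformity theorem.

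Call an $\bE_4$-ring $R$ \emph{sparse} if $\pi_*R=A[x_1,x_2,\ldots]$, where $A$ is a subring of $\bQ$, the degrees $0<|x_1|\leq|x_2|\leq\ldots$ are even, and the sequence $|x_m|-m$ is unbounded above. Both $\MU$ and the Brown--Peterson spectrum $\BP$ are sparse. We write $\Gamma_I$ for local cohomology at an ideal $I$.

\begin{mainthm}[Theorem~\ref{Uniform}]\label{ThmA}
    Let $R$ be a sparse $\bE_4$-ring and $\cF$ a non-empty set of finitely generated homogeneous ideals of $\pi_*R$, closed under products. Let $Y\to P$ be a map of $R$-modules such that $P$ is compact and each element of $\pi_*Y$ is annihilated by a member of $\cF$. Then each homogeneous element in the image of $\pi_*Y\to\pi_*P$ lifts to $\pi_*\Gamma_IP$ for some $I\in\cF$.
\end{mainthm}

To prove this, we approximate $P$ by a module over a spherical polynomial ring which involves only the first $m$ variables. Passing to the generic fibre with respect to the other variables cuts the cohomological dimension down to $m+1$, and sparseness lets us make the approximation accurate beyond that range. We then return from the generic fibre by translating those variables by a nilpotent amount, which does not affect local cohomology. The last step is a version over the sphere of the action of differential operators on local cohomology used by Lyubeznik \cite{Lyu}. Combining Theorem~\ref{ThmA} with the analysis of the stalks, we obtain:

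\begin{mainthm}[Theorem~\ref{Main}]\label{ThmB}
    The telescope conjecture holds in $\cD(R)$ for every sparse $\bE_4$-ring $R$, in particular for $\MU$ and $\BP$. The smashing subcategories of $\cD(R)$ are in bijection with the Thomason subsets of the homogeneous spectrum $\Spech(\pi_*R)$.
\end{mainthm}

As an application, the smashing subcategories of $\cD(\MU)$ form a spatial frame (Corollary~\ref{Consequences}). Spatiality fails for some commutative rings \cite{BH} and is an open problem for spectra (see \cite{Lia}). The last section extends Theorem~\ref{ThmB} to periodic complex cobordism, where all primes of the Lazard ring play a role, and not only the homogeneous ones.

\subsection*{Structure of the paper}
\textbf{Section~\ref{Sec1}} collects what we need on ring spectra, local cohomology and smashing subcategories. In \textbf{Section~\ref{Sec2}}, we use residue fields to attach a Thomason subset to each smashing subcategory. \textbf{Section~\ref{Sec3}} develops the approximation of compact modules and contains the proofs of Theorems~\ref{ThmA} and~\ref{ThmB}. \textbf{Section~\ref{Sec4}} treats the periodic case.

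\section{Preliminaries}\label{Sec1}
\subsection{Modules over ring spectra}
Ring spectra and their modules are understood in the sense of \cite{HA}. A spectrum $Y$ is \emph{$n$-connective} if $\pi_jY=0$ for $j<n$. For an $\bE_4$-ring $E$, the homotopy category $\cD(E)$ of left $E$-modules is a symmetric monoidal triangulated category \cite{Man}, whose product we denote by $\otimes$. Its compact objects form the thick subcategory $\thick\langle E\rangle$, and every module is a filtered colimit of compact ones. Since the unit generates, the localizing subcategory $\Loc\langle\mathcal{X}\rangle$ generated by any class $\mathcal{X}$ is a tensor ideal. We allow $\bE_4$-rings only in order to include $\BP$, and the reader interested in $\MU$ may assume all of them to be $\bE_\infty$.

\begin{defn}\label{SparseDef}
    An $\bE_4$-ring $R$ is \emph{polynomial} if
    \[R_*:=\pi_*R=A[x_1,x_2,\ldots]\]
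    for a subring $A\subseteq\bQ$ and generators of even degrees $0<|x_1|\leq|x_2|\leq\ldots$. It is \emph{sparse} if, in addition, the sequence $|x_m|-m$ is unbounded above. We write $R_{(n)}=A[x_1,\ldots,x_n]$.
\end{defn}

\begin{exmp}
    The $\bE_\infty$-ring $\MU$ is sparse, as $|x_m|-m=m$. So are $\MU_{(p)}$, $\mathrm{MSO}[1/2]$, $\mathrm{MSU}[1/2]$ and $\mathrm{MSp}[1/2]$ (see \cite{Sto} for their homotopy rings). The spectrum $\BP$ is an $\bE_4$-ring by \cite{BM}, and it is sparse because its generators have degrees $2p^m-2$.
\end{exmp}

\begin{lem}\label{FinPres}
    Let $R$ be polynomial and $P\in\cD(R)$ compact. Then $\pi_*P\cong R_*\otimes_{R_{(n)}}M$ for some $n$ and some finitely generated graded $R_{(n)}$-module $M$. In particular, $\pi_*P$ has a finite resolution by finitely generated graded free $R_*$-modules.
\begin{proof}
    The ring $R_*$ is a directed union of noetherian rings along flat maps, so it is coherent. Hence the modules with finitely presented homotopy form a thick subcategory containing $R$. A finite presentation of $\pi_*P$ involves finitely many variables, which gives $M$. The ring $R_{(n)}$ is noetherian of finite global dimension, and its finitely generated graded projective modules are free since $A$ is a principal ideal domain. Thus $M$ has a finite graded free resolution, which stays exact after base change to $R_*$.
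\end{proof}
\end{lem}

\subsection{Local cohomology}
Let $E$ be an $\bE_4$-ring. For $g\in\pi_*E$ homogeneous of even degree, let $\eta_g:E\to K(g)$ be the cofibre of $g:\Sigma^{|g|}E\to E$. For a sequence $\bg=(g_1,\ldots,g_r)$ of such elements, the \emph{Koszul object} $K(\bg)$ is the tensor product of the $K(g_i)$, and $\eta_\bg:E\to K(\bg)$ is the tensor product of the $\eta_{g_i}$. If $I$ is the ideal generated by $\bg$, we put
\[\Gamma_IY=\Big(\bigotimes_{i=1}^r\fib\big(E\to E[g_i^{-1}]\big)\Big)\otimes Y\]
and define $L_IY$ by the cofibre sequence $\Gamma_IY\to Y\to L_IY$. A module $Y$ is \emph{$I$-torsion} if each element of $\pi_*Y$ is annihilated by a power of $I$, equivalently, if $Y[g_i^{-1}]=0$ for all $i$. The following facts are standard (see \cite{GM}), and we indicate their proof.

\begin{lem}\label{LocCoh}\hfill
    \begin{enumerate}
        \item $L_IY$ has a finite filtration whose factors are the modules $\Sigma^{-s}Y[(g_{i_0}\cdots g_{i_s})^{-1}]$, for $0\leq s\leq r-1$ and $i_0<\ldots<i_s$.
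        \item The $I$-torsion modules are exactly the objects of $\Loc\langle K(\bg)\rangle$, and $L_I$ is the Bousfield localization with this kernel. In particular, $L_I$ depends only on the radical of $I$, and an inclusion $I'\subseteq I$ induces a canonical transformation $L_I\to L_{I'}$.
    \end{enumerate}
\begin{proof}
    (1) The module $\Gamma_IY$ is the total fibre of the cube of localizations of $Y$. Filter this cube by the number of inverted elements.

    \noindent(2) The $I$-torsion modules form a localizing subcategory containing $K(\bg)$. The fibre of $E\to E[g^{-1}]$ is a colimit of shifts of the objects $K(g^a)\in\thick\langle K(g)\rangle$, so $\Gamma_IY\in\Loc\langle K(\bg)\rangle$ for all $Y$. If $Y$ is $I$-torsion, then $\Gamma_IY\cong Y$ by (1). Finally, an $I$-torsion module has no non-zero map to a module on which some $g_i$ acts invertibly, hence, by (1), none to a module of the form $L_IY$.
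\end{proof}
\end{lem}

\subsection{Smashing subcategories}
A localizing subcategory $\cL\subseteq\cD(E)$ is \emph{smashing} if it is the kernel of a Bousfield localization which preserves coproducts. In this case there is a triangle
\begin{equation}\label{Idem}
    e\longrightarrow E\longrightarrow f\longrightarrow\Sigma e
\end{equation}
such that $e\otimes f=0$ and $\cL=\{Y\mid f\otimes Y=0\}$ (see \cite[\S3.3]{HPS} or \cite{BF}). Thus $f\to f\otimes f$ is invertible, and so is $e\otimes Y\to Y$ for every $Y\in\cL$. A localizing subcategory generated by compact objects of $\cD(E)$ is smashing, and the \emph{telescope conjecture} holds in $\cD(E)$ if the converse is true.

As in Krause's approach \cite{Kra}, we will study \eqref{Idem} through its effect on compact objects.

\begin{rem}\label{Test}
    Let $a$ be a morphism in $\cD(E)$. If $\pi_*(a\otimes P)=0$ for all compact $P$, then $\pi_*(a\otimes Y)=0$ for all $Y$, because $Y$ is a filtered colimit of compact modules. The same is true for the localization of $\pi_*$ at a prime ideal.
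\end{rem}

Let $R$ be polynomial. We denote by $\Spech(R_*)$ the set of all homogeneous prime ideals of $R_*$ and by $V(\fa)$ the set of those containing a homogeneous ideal $\fa$. A subset $Z\subseteq\Spech(R_*)$ is \emph{Thomason} if it is a union of sets $V(I)$ with $I$ finitely generated. It determines the smashing subcategory
\[\cD_Z=\Loc\langle K(\bg)\mid V(\bg)\subseteq Z\rangle.\]

\section{Supports of smashing subcategories}\label{Sec2}
In this section $R$ is a polynomial $\bE_4$-ring, not necessarily sparse. For a prime $\p\in\Spech(R_*)$, the subscript $\p$ denotes the ordinary localization of a module over the commutative ring $R_*$, with the grading forgotten.

\subsection{Residue fields}
We start with a well-known property of Koszul objects (see \cite{Str}).

\begin{lem}\label{Products}
    Let $g\in R_*$ be homogeneous and non-zero. Then $g$ acts as zero on $K(g)$, and there is a map $\mu_g:K(g)\otimes K(g)\to K(g)$ such that $\mu_g\circ(\eta_g\otimes\id)=\id$.
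\begin{proof}
    Since $R_*$ is a domain, $\pi_*K(g)=R_*/(g)$ lies in even degrees. The map $g:\Sigma^{|g|}K(g)\to K(g)$ vanishes on the bottom cell. So it factors through the top cell, that is, through an element of $\pi_{2|g|+1}K(g)=0$. Hence its cofibre $\eta_g\otimes\id$ is a split monomorphism.
\end{proof}
\end{lem}

Fix a choice of $\mu_g$ for each $g$. For a sequence $\bg$ of non-zero homogeneous elements, their tensor product is a map $\mu_\bg:K(\bg)\otimes K(\bg)\to K(\bg)$ with $\mu_\bg\circ(\eta_\bg\otimes\id)=\id$. These maps are compatible with the maps $\id\otimes\eta_g:K(\bg)\to K(\bg,g)$, because $\mu_g\circ(\eta_g\otimes\eta_g)=\eta_g$.

Let $\p\in\Spech(R_*)$. Write $\cO_n$ for the localization of $R_{(n)}$ at $\p\cap R_{(n)}$, and $\cO=\bigcup_n\cO_n$ for the local ring of $R_*$ at $\p$, with residue field $\kp$. Each $\cO_n\to\cO_{n+1}$ is a flat local map of regular local rings with regular closed fibre. Thus a regular system of parameters of $\cO_n$ is part of one of $\cO_{n+1}$ \cite[Theorems 14.2, 15.1]{Mat}. Since $\p$ is homogeneous, we can therefore choose a finite or infinite sequence $t_1,t_2,\ldots$ of homogeneous elements of $\p$ with the following property: for every $n$, the first $r(n)=\dim\cO_n$ of them lie in $R_{(n)}$ and form a regular system of parameters of $\cO_n$. By flatness, $t_1,t_2,\ldots$ is a regular sequence in $\cO$, and it generates the maximal ideal.

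\begin{defn}
    For $Y\in\cD(R)$ we put
    \[h_\p(Y)=\varinjlim_j\ \pi_*\big(K(t_1,\ldots,t_j)\otimes Y\big)_\p.\]
\end{defn}

\begin{prop}\label{Kunneth}
    The functor $h_\p$ is homological, preserves coproducts and filtered colimits, and takes values in $\kp$-vector spaces. Moreover:
    \begin{enumerate}
        \item $h_\p(R)=\kp$, and $h_\p(X\otimes Y)\cong h_\p(X)\otimes_{\kp}h_\p(Y)$ for all $X$ and $Y$;
        \item $h_\p(K(\bg))\neq0$ if and only if $\p\in V(\bg)$.
    \end{enumerate}
\begin{proof}
    Every $t_j$ acts as zero on $h_\p(Y)$ by Lemma~\ref{Products}, and the other initial claims are clear.

    \noindent(1) By regularity, $\pi_*K(t_1,\ldots,t_j)_\p=\cO/(t_1,\ldots,t_j)$, so that $h_\p(R)=\kp$. The maps $\mu_{(t_1,\ldots,t_j)}$ induce a natural map $h_\p(X)\otimes_{\kp}h_\p(Y)\to h_\p(X\otimes Y)$. It is bijective when $X$ and $Y$ are shifts of $R$. Both sides are homological and preserve coproducts in each variable, so it is always bijective.

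    \noindent(2) An element $g$ acts invertibly on $\kp$ exactly when $g\notin\p$. This settles the case of one element, and (1) gives the general case.
\end{proof}
\end{prop}

In contrast with the noetherian case, these functors do not detect vanishing.

\begin{exmp}\label{Invisible}
    Let $X_n$ be $K(x_1^2,\ldots,x_n^2)$ shifted down by $|x_1|+\ldots+|x_n|$, and let $X$ be the colimit of the maps $\id\otimes\,x_n\eta_{x_n^2}:X_{n-1}\to X_n$. The unit of $X_0=R$ is sent to $x_1\cdots x_n\neq0$ in $R_*/(x_1^2,\ldots,x_n^2)$, so $X\neq0$. If $x_i\notin\p$ for some $i$, then $h_\p(X_n)=0$ for $n\geq i$. Otherwise $h_\p$ kills all the transition maps. Hence $h_\p(X)=0$ for every $\p$.
\end{exmp}

\subsection{Stalks of smashing subcategories}
For the rest of the section, fix a smashing subcategory $\cL\subseteq\cD(R)$ with triangle \eqref{Idem}. For the object $e$, the residue field does detect the vanishing of the stalk. The use of Krull's intersection theorem for this purpose follows \cite{Nee, Hrb}.

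\begin{prop}\label{Stalk}
    If $h_\p(e)=0$, then $\pi_*(Y)_\p=0$ for every $Y\in\cL$.
\begin{proof}
    Since $e\otimes Y\to Y$ is invertible for $Y\in\cL$, Remark~\ref{Test} reduces us to the following claim: if $P$ is compact and $z\in\pi_*P$ lies in the image of $\pi_*(e\otimes P)$, then $z$ vanishes in $\pi_*(P)_\p$. By Lemma~\ref{FinPres}, for $n$ large we can write $\pi_*P=R_*\otimes_{R_{(n)}}M$ with $z\in M$. Put $r=r(n)$ and
    \[\oO=\cO/(t_{r+1},t_{r+2},\ldots),\qquad G(Y)=\varinjlim_j\ \pi_*\big(K(t_{r+1},\ldots,t_j)\otimes Y\big)_\p.\]
    By Lemma~\ref{Products}, $G$ is a homological functor with values in $\oO$-modules. We record three facts.

    (a) The ring $\oO$ is the directed colimit of the rings $\oO_l=\cO_l/(t_{r+1},\ldots,t_{r(l)})$ for $l\geq n$, starting with $\oO_n=\cO_n$. Each of them is regular local, with regular system of parameters $t_1,\ldots,t_r$. Hence $\Tor_1^{\oO_l}(\oO_l/(t_1,\ldots,t_r),\oO_{l+1})=0$, and the transition maps are flat by the local criterion \cite[Theorem 22.3]{Mat}. So $\oO$ is coherent and faithfully flat over every $\oO_l$.

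    (b) If $N$ is a finitely presented $\oO$-module, then $\bigcap_at_i^aN=0$ for $1\leq i\leq r$. Indeed, given an element $v$ of this intersection, write $N=\oO\otimes_{\oO_l}N_l$ with $N_l$ finitely generated and $v\in N_l$. By faithful flatness $v\in\bigcap_at_i^aN_l$, which is zero by Krull's theorem.

    (c) We have $G(P)=\oO\otimes_{R_{(n)}}M$. Indeed, for $r\leq j\leq r(l)$ the sequence $t_1,\ldots,t_r$ is regular on $\cO_l/(t_{r+1},\ldots,t_j)$. As in (a), this ring is flat over $\cO_n$, and hence so is $\cO/(t_{r+1},\ldots,t_j)$. Thus the $\cO$-regular sequence $t_{r+1},t_{r+2},\ldots$ stays regular on $\pi_*(P)_\p=\cO\otimes_{R_{(n)}}M$, which gives the formula. Likewise $G(R)=\oO$, so by coherence $G$ sends compact objects to finitely presented modules.

    Suppose that $z\neq0$ in $\pi_*(P)_\p$. Then $z\neq0$ in $\cO_n\otimes_{R_{(n)}}M$, and so $z\neq0$ in $G(P)$ by (a) and (c). By (b) there is $a_1\geq1$ with $z\notin t_1^{a_1}G(P)$, which means that $z$ has non-zero image in $G(K(t_1^{a_1})\otimes P)$. This module is again finitely presented. Repeating the argument with $t_2,\ldots,t_r$, we find that $z$ has non-zero image in $G(W\otimes P)$ for some $W=K(t_1^{a_1},\ldots,t_r^{a_r})$. That image comes from $G(W\otimes e\otimes P)$. However, $W\in\thick\langle K(t_1,\ldots,t_r)\rangle$ and
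    \[G\big(K(t_1,\ldots,t_r)\otimes e\otimes P\big)=h_\p(e\otimes P)=0.\]
    Hence $G(W\otimes e\otimes P)=0$, a contradiction.
\end{proof}
\end{prop}

\begin{defn}
    The \emph{support} of $\cL$ is the set $Z(\cL)=\{\p\in\Spech(R_*)\mid h_\p(f)=0\}$.
\end{defn}

\begin{thm}\label{Support}
    Let $R$ be polynomial, $\cL\subseteq\cD(R)$ smashing, and $Z=Z(\cL)$. Then:
    \begin{enumerate}
        \item $Z$ is Thomason and $\cD_Z\subseteq\cL$;
        \item If $Y\in\cL$, then each element of $\pi_*Y$ is annihilated by a finitely generated homogeneous ideal $I$ with $V(I)\subseteq Z$.
    \end{enumerate}
\begin{proof}
    We have $e\otimes f=0$ and $h_\p(R)\neq0$. By Proposition~\ref{Kunneth} (1), exactly one of $h_\p(e)$ and $h_\p(f)$ vanishes. Together with Proposition~\ref{Stalk}, this gives $Z=\{\p\mid\pi_*(e)_\p\neq0\}$, so $Z$ is closed under specialization. Proposition~\ref{Kunneth} also shows that $K(\bg)\in\cL$ implies $V(\bg)\subseteq Z$. We claim that
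    \begin{equation}\label{Claim}
        \text{every homogeneous ideal $\fa$ with $V(\fa)\subseteq Z$ contains a sequence $\bg$ with $K(\bg)\in\cL$.}
    \end{equation}
    Here and below, sequences are finite and consist of non-zero homogeneous elements.

    Assume that $\fa$ contains no such sequence. By Zorn's lemma, it lies in a homogeneous ideal $\q$ which is maximal among those containing no such sequence. It is proper since $K(1)=0$. Let $a\notin\q$ be homogeneous. By maximality, $K(\bg')\in\cL$ for a sequence $\bg'$ in $\q+(a)$. Choose $\bg$ in $\q$ such that $\bg'$ lies in the ideal $(\bg,a)$. Then $K(\bg,a)\in\Loc\langle K(\bg')\rangle\subseteq\cL$ by Lemma~\ref{LocCoh} (2). In other words, $a$ acts invertibly on $K(\bg)\otimes f$, and this remains true if we add entries to $\bg$.

    It follows that $\q$ is prime. Indeed, if $a,b\notin\q$ are homogeneous, then $ab$ acts invertibly on $K(\bg)\otimes f$ for some $\bg$ in $\q$. So $K(\bg,ab)\in\cL$, and hence $ab\notin\q$.

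    Now $\q\in V(\fa)\subseteq Z$, so the unit $R\to f$ vanishes in $h_\q(f)$. This means that, for some sequence $\bg$ in $\q$, the map $\upsilon:R\to K(\bg)\otimes f$ given by $\eta_\bg$ and the unit of $f$ is annihilated by an element $a\notin\q$. We can take $a$ homogeneous, as the annihilator of $\upsilon$ is a homogeneous ideal. After adding entries to $\bg$ we may assume that $a$ acts invertibly on $K(\bg)\otimes f$, so $\upsilon=0$. But $\upsilon\otimes\id_{K(\bg)\otimes f}$ is a split monomorphism, by Lemma~\ref{Products} and because $f\to f\otimes f$ is invertible. Hence $K(\bg)\otimes f=0$, against the choice of $\q$. This proves \eqref{Claim}.

    \noindent(1) If $\p\in Z$, then $V(\p)\subseteq Z$, so \eqref{Claim} provides $\bg$ with $\p\in V(\bg)\subseteq Z$. Thus $Z$ is Thomason. If $V(\bg)\subseteq Z$, then \eqref{Claim} provides $\bg'$ in the ideal $(\bg)$ with $K(\bg')\in\cL$, and $K(\bg)\in\Loc\langle K(\bg')\rangle\subseteq\cL$.

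    \noindent(2) It is enough to consider a homogeneous element. By Proposition~\ref{Stalk}, its annihilator $\fa$ satisfies $V(\fa)\subseteq Z$, and we apply \eqref{Claim}.
\end{proof}
\end{thm}

\section{Modules over sparse rings}\label{Sec3}
Theorem~\ref{Support} shows that the objects of $\cL$ have the same torsion properties as those of $\cD_Z$. The aim of this section is to turn this into the equality $\cL=\cD_Z$. We keep the notation of Definition~\ref{SparseDef}, and write $\wedge$ for the tensor product over the sphere spectrum $\bS$.

\subsection{Spherical polynomial rings}
Let $\bS_A$ be the localization of $\bS$ with $\pi_0\bS_A=A$, and let $\bS[y]=\Sigma^\infty_+\bN$. This is an $\bE_\infty$-ring, and its underlying $\bE_1$-ring is free on the generator $y$ of degree zero. Consider the connective $\bE_\infty$-rings
\[B_m=\bS_A\wedge\bS[y_1]\wedge\ldots\wedge\bS[y_m]\quad\text{and}\quad B=\varinjlim_mB_m,\]
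so that $\pi_0B=A[y_1,y_2,\ldots]$. Let $S_m$ be the set of polynomials in $A[y_{m+1},y_{m+2},\ldots]$ whose coefficients generate the unit ideal of $A$. It is multiplicatively closed by Gauss's lemma.

Fix a non-empty set $\cF$ of finitely generated ideals of $\pi_0B$, closed under products. It is directed by reverse inclusion, and for a $B$-module $W$ we put
\[H_j(W)=\varinjlim_{I\in\cF}\pi_j(L_IW).\]
The functor $H_*$ is homological and preserves filtered colimits. Inverting $S_m$ bounds its amplitude.

\begin{lem}\label{Amplitude}
    Let $W$ be a $B$-module. Then $S_m^{-1}H_0(W)=0$ in each of the following cases:
    \begin{enumerate}
        \item $W$ is $(m+2)$-connective;
        \item $W$ is connective and each element of $\pi_*W$ is annihilated by a member of $\cF$.
    \end{enumerate}
\begin{proof}
    (1) In the ring $\Lambda=S_m^{-1}A[y_{m+1},y_{m+2},\ldots]$, each element is a unit times an element of $A$. So $\Lambda$ is a principal ideal domain, and $S_m^{-1}\pi_0B=\Lambda[y_1,\ldots,y_m]$ has Krull dimension at most $m+1$. By Kronecker's theorem \cite{Coq}, a finitely generated ideal in a commutative ring of dimension at most $d$ has the same radical as an ideal with $d+1$ generators. Hence, for any $I\in\cF$, the module $S_m^{-1}L_IW=L_I(S_m^{-1}W)$ can be computed over $S_m^{-1}B$ from a sequence of $m+2$ elements of degree zero. By Lemma~\ref{LocCoh} (1) it is $1$-connective.

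    \noindent(2) The functor $H_*$ vanishes on a discrete module annihilated by a member of $\cF$. Each $\pi_jW$ is a directed union of such modules, so $H_*(\tau_{\leq m+1}W)=0$. Now apply (1) to $\tau_{\geq m+2}W$.
\end{proof}
\end{lem}

For modules defined over $B_m$, nothing is lost by inverting $S_m$. The ideal $I$ in the next statement is arbitrary, and may involve any of the variables.

\begin{prop}\label{Translation}
    Let $Q_0$ be a $B_m$-module, $Q=B\otimes_{B_m}Q_0$, and $I\subseteq\pi_0B$ a finitely generated ideal. Denote by $N$ the kernel of
    \[\pi_0Q=(\pi_0Q_0)[y_{m+1},y_{m+2},\ldots]\longrightarrow\pi_0L_IQ.\]
    If $z\in\pi_0Q_0$ and $sz\in N$ for some $s\in S_m$, then $z\in N$.
\begin{proof}
    For $i>m$, define the divided derivatives $\partial_i^{(j)}$ on $\pi_0Q$ by $q(y_i+t)=\sum_j\partial_i^{(j)}(q)\,t^j$. We first show that they preserve $N$.

    Fix $i>m$ and $n\geq1$. Write $B=B^\circ\wedge\bS[y_i]$, where $B^\circ$ involves all the other variables, and $Q=B\otimes_{B^\circ}Q^\circ$ with $Q^\circ=B^\circ\otimes_{B_m}Q_0$. Let $T$ be the suspension spectrum of the pointed commutative monoid $\{0,1,t,\ldots,t^{n-1}\}$ with $t^n=0$. It is an $\bE_\infty$-ring, free over $\bS$ on $1,t,\ldots,t^{n-1}$. The ring $B\wedge T$ is the free $\bE_1$-algebra on the generator $y_i$ over the $\bE_\infty$-ring $B^\circ\wedge T$. So there is an endomorphism $\sigma$ of this $\bE_1$-algebra with $\sigma(y_i)=y_i+t$. It is an equivalence, as one sees on homotopy groups. Since
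    \[Q\wedge T=(B\wedge T)\otimes_{B^\circ\wedge T}(Q^\circ\wedge T),\]
    the map $\sigma$ induces an equivalence of left $B\wedge T$-modules $\theta:Q\wedge T\to\sigma^*(Q\wedge T)$, where $\sigma^*$ is restriction of scalars. On $\pi_0$ it is the substitution of $y_i+t$ for $y_i$.

    Let $q\in N$, so that $q$ lifts to $\pi_0\Gamma_IQ$. Then $q(y_i-t)$ lies in the image of the map induced on $\pi_0$ by
    \[\sigma^*(\Gamma_IQ\wedge T)\longrightarrow\sigma^*(Q\wedge T)\xrightarrow{\ \theta^{-1}\ }Q\wedge T.\]
    View this as a map of $B$-modules through the standard inclusion $B\to B\wedge T$. An element $g\in I$ acts on the homotopy $(\pi_*\Gamma_IQ)[t]/(t^n)$ of the source as $\sigma(g)$, which is congruent to $g$ modulo the nilpotent element $t$. Hence the source is $I$-torsion, and $L_I$ kills it. Therefore $q(y_i-t)=\sum_j(-t)^j\partial_i^{(j)}(q)$ vanishes in
    \[\pi_0L_I(Q\wedge T)=\bigoplus_{j<n}(\pi_0L_IQ)\,t^j.\]
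    As $n$ is arbitrary, $\partial_i^{(j)}(q)\in N$ for all $j$.

    Finally, write $s=\sum_\nu a_\nu y^\nu$ with $a_\nu\in A$, and let $y^\nu$ be a monomial of maximal total degree in $s$. Applying $\prod_i\partial_i^{(\nu_i)}$ to $sz$ gives $a_\nu z\in N$. Subtracting $a_\nu y^\nu z$ from $sz$ and repeating, we get $a_\nu z\in N$ for all $\nu$. The coefficients $a_\nu$ generate the unit ideal, so $z\in N$.
\end{proof}
\end{prop}

\subsection{Approximation of compacts}
We now turn $R$-modules into connective $B$-modules. For this we use $\bZ$-graded spectra with the Day convolution product. We call the extra grading the \emph{weight}, and apply truncations weight by weight. The direct sum over all weights is a symmetric monoidal functor to spectra, by means of which we forget the grading.

By \cite[\S3.4]{Rot}, there is a graded $\bE_2$-ring $\bS[\beta^{\pm1}]$ whose component of weight $w\in\bZ$ is $\Sigma^{-2w}\bS$, generated by the $w$-th power of an invertible class $\beta$. For $Y\in\cD(R)$ we put
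\[Y[\beta^{\pm1}]=Y\wedge\bS[\beta^{\pm1}]\quad\text{and}\quad\wt{Y}=\tau_{\geq0}\big(Y[\beta^{\pm1}]\big).\]
Then $\wt{R}$ is a graded $\bE_2$-ring, $\wt{Y}\to Y[\beta^{\pm1}]$ is a natural map of graded $\wt{R}$-modules, and
\begin{equation}\label{Shear}
    \pi_j\wt{Y}=\bigoplus_{w\in\bZ}\pi_{j+2w}Y\qquad\text{for }j\geq0,
\end{equation}
where the summand indexed by $w$ has weight $w$. In particular $\pi_0\wt{R}\cong R_*$, with $x_i$ in weight $|x_i|/2$.

Give $y_i$ the weight $|x_i|/2$, so that $B_m$ and $B$ become graded $\bE_\infty$-rings. By freeness, there are maps of graded $\bE_1$-rings $\bS[y_i]\to\wt{R}$ sending $y_i$ to $x_i$. An $\bE_2$-ring is an algebra object in $\bE_1$-rings \cite[Theorem 5.1.2.2]{HA}, so these maps can be multiplied together. Passing to the colimit, and using that $\wt{R}$ is $A$-local, we obtain a map of graded $\bE_1$-rings
\[B\longrightarrow\wt{R}\]
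which is an isomorphism on $\pi_0$. This is the method of twisted monoid rings of \cite{HHR}. We use this map to identify $\pi_0B$ with $R_*$, and to regard $\wt{Y}$ and $Y[\beta^{\pm1}]$ as graded $B$-modules.

\begin{prop}\label{Approx}
    Let $R$ be sparse and $P\in\cD(R)$ compact. Then there exist $m\geq0$, a graded $B_m$-module $Q_0$, and a map of graded $B$-modules
    \[Q=B\otimes_{B_m}Q_0\longrightarrow\wt{P}\]
    whose fibre is $(m+2)$-connective, such that $\pi_0Q_0\to\pi_0Q$ is bijective in weight zero.
\begin{proof}
    By Lemma~\ref{FinPres}, there are integers $b\leq0\leq c$ such that $\pi_*P$ has a finite graded free resolution with all generators in degrees between $b$ and $c$. By \eqref{Shear}, each $\pi_j\wt{P}$ is concentrated in weights $\geq(b-j)/2$ and has a finite free resolution over $\pi_0B$ with generators of weights $\leq c/2$.

    Let $B\to\bS_A$ be the projection to weight zero. We claim that $\bS_A\otimes_B\wt{P}$ is concentrated in weights $\leq c/2$. Since $\bS_A\otimes_B\pi_0B\cong A$ has weight zero, the resolutions above prove the claim for the discrete modules $\pi_j\wt{P}$ in place of $\wt{P}$, hence for every truncation $\tau_{\leq j}\wt{P}$. It follows for $\wt{P}$ because $\bS_A\otimes_B\tau_{\geq j+1}\wt{P}$ is $(j+1)$-connective.

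    Denote by $B(w)$ the free graded $B$-module on a generator of weight $w$. We construct inductively maps $F_j\to\wt{P}$ whose cofibres $C_j$ are $(j+1)$-connective, and such that
    \[F_j\in\Loc\langle B(w)\mid(b-j)/2\leq w\leq c/2\rangle.\]
    Start with $F_{-1}=0$, and suppose that $F_{j-1}$ is given. The exact sequence
    \[\pi_j\wt{P}\longrightarrow\pi_jC_{j-1}\longrightarrow\pi_{j-1}F_{j-1}\]
    shows that $\pi_jC_{j-1}$ is concentrated in weights $\geq(b-j)/2$. As $C_{j-1}$ is $j$-connective, we have
    \[A\otimes_{\pi_0B}\pi_jC_{j-1}=\pi_j(\bS_A\otimes_BC_{j-1}),\]
    and this lies in weights $\leq c/2$ by the claim and the inductive hypothesis. By the graded Nakayama lemma, $\pi_jC_{j-1}$ is generated in weights between $(b-j)/2$ and $c/2$. So there is a map $D\to C_{j-1}$, surjective on $\pi_j$, where $D$ is a coproduct of modules $\Sigma^jB(w)$ with $w$ in this range. Let $F_j$ be the pullback of $\wt{P}\to C_{j-1}\leftarrow D$. It is an extension of $D$ by $F_{j-1}$, and the cofibre of $F_j\to\wt{P}$ is that of $D\to C_{j-1}$, which is $(j+1)$-connective.

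    Since $R$ is sparse, we can choose $m$ such that
    \begin{equation}\label{Choice}
        |x_{m+1}|>c-b+m+2.
    \end{equation}
    Put $Q=F_{m+2}$, so that the fibre of $Q\to\wt{P}$ is $(m+2)$-connective. Let $J$ be the set of integers between $(b-m-2)/2$ and $c/2$. For $w,w'\in J$, the mapping spectrum from $B(w)$ to $B(w')$ is the component of $B$ of weight $w-w'$. By \eqref{Choice} this weight is smaller than that of $y_{m+1}$, so the component agrees with that of $B_m$. Since the generators are compact, base change is an equivalence
    \[\Loc\langle B_m(w)\mid w\in J\rangle\longrightarrow\Loc\langle B(w)\mid w\in J\rangle.\]
    Hence $Q\cong B\otimes_{B_m}Q_0$, where $Q_0$ is concentrated in weights $\geq(b-m-2)/2$. By \eqref{Choice} and $c\geq0$, the product of a homogeneous element of $\pi_0Q_0$ with a non-constant monomial in $y_{m+1},y_{m+2},\ldots$ has positive weight. This gives the last assertion.
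\end{proof}
\end{prop}

\subsection{Main results}
We can now prove the uniformity theorem.

\begin{thm}\label{Uniform}
    Let $R$ be a sparse $\bE_4$-ring and $\cF$ a non-empty set of finitely generated homogeneous ideals of $R_*$, closed under products. Let $Y\to P$ be a map in $\cD(R)$ such that $P$ is compact and each element of $\pi_*Y$ is annihilated by a member of $\cF$. Then each homogeneous element $z$ in the image of $\pi_*Y\to\pi_*P$ lifts to $\pi_*\Gamma_IP$ for some $I\in\cF$.
\begin{proof}
    After a shift, we may assume that $z\in\pi_0P$. By \eqref{Shear}, we can view $z$ as an element of weight zero of $\pi_0\wt{P}$, and it lies in the image of $\pi_0\wt{Y}$. Take $m$ and $Q=B\otimes_{B_m}Q_0\to\wt{P}$ as in Proposition~\ref{Approx}. This map is bijective on $\pi_0$, so $z$ is the image of an element $z_0\in\pi_0Q_0$. From now on we forget the weights, and regard $\cF$ as a set of ideals of $\pi_0B$.

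    By Lemma~\ref{Amplitude} (2) we have $S_m^{-1}H_0(\wt{Y})=0$, so $z$ vanishes in $S_m^{-1}H_0(\wt{P})$. By Lemma~\ref{Amplitude} (1), applied to the fibre of $Q\to\wt{P}$, the map
    \[S_m^{-1}H_0(Q)\longrightarrow S_m^{-1}H_0(\wt{P})\]
    is injective. Hence there are $s\in S_m$ and $I\in\cF$ such that $sz_0$ vanishes in $\pi_0L_IQ$. By Proposition~\ref{Translation}, so does $z_0$. Thus $z_0$ lifts to $\pi_0\Gamma_IQ$.

    It remains to pass from $B$ back to $R$. Consider the composite of maps of $B$-modules
    \[\Gamma_IQ\longrightarrow Q\longrightarrow\wt{P}\longrightarrow P[\beta^{\pm1}]\longrightarrow(L_IP)[\beta^{\pm1}],\]
    where $\Gamma_IQ$ is formed over $B$ and $L_IP$ over $R$. By Lemma~\ref{LocCoh} (1), the target has a finite filtration by $B$-modules such that, on each factor, some generator of $I$ acts invertibly. The source is $I$-torsion, so the composite is zero. Hence $z$ vanishes in $\pi_0\big((L_IP)[\beta^{\pm1}]\big)$, whose summand of weight zero is $\pi_0L_IP$. Therefore $z$ lifts to $\pi_0\Gamma_IP$.
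\end{proof}
\end{thm}

\begin{thm}\label{Main}
    Let $R$ be a sparse $\bE_4$-ring. Then the assignments $Z\mapsto\cD_Z$ and $\cL\mapsto Z(\cL)$ are mutually inverse order preserving bijections
    \[\{\text{Thomason subsets of }\Spech(R_*)\}\longleftrightarrow\{\text{smashing subcategories of }\cD(R)\}.\]
    In particular, the telescope conjecture holds in $\cD(R)$.
\begin{proof}
    Let $\cL$ be smashing, with triangle \eqref{Idem}, and put $Z=Z(\cL)$. By Theorem~\ref{Support} (1), $Z$ is Thomason and $\cD_Z\subseteq\cL$. Let $R\to f_Z$ be the localization of $R$ with kernel $\cD_Z$, and let $a$ be the composite $e\to R\to f_Z$. Denote by $\cF$ the set of finitely generated homogeneous ideals $I$ with $V(I)\subseteq Z$.

    Let $P$ be compact. By Theorem~\ref{Support} (2), the map $e\otimes P\to P$ satisfies the hypotheses of Theorem~\ref{Uniform}. So each homogeneous element in the image of $\pi_*(e\otimes P)$ lifts to $\pi_*\Gamma_IP$ for some $I\in\cF$. Since $\Gamma_IP\in\cD_Z$, this element vanishes in $\pi_*(f_Z\otimes P)$. Thus $\pi_*(a\otimes P)=0$, and by Remark~\ref{Test} we get $\pi_*(a\otimes Y)=0$ for every $Y$. For $Y=e\otimes f_Z$ the map $a\otimes Y$ is invertible, so $e\otimes f_Z=0$. Hence $e\in\cD_Z$. Every $X\in\cL$ is isomorphic to $e\otimes X$, and we conclude that $\cL=\cD_Z$.

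    Conversely, let $Z$ be any Thomason subset. If $\p\in Z$, then $\p\in V(\bg)\subseteq Z$ for some $\bg$, and $K(\bg)\otimes f_Z=0$ gives $h_\p(f_Z)=0$ by Proposition~\ref{Kunneth}. If $\p\notin Z$, then $h_\p$ vanishes on the generators of $\cD_Z$, hence on $\cD_Z$, so that $h_\p(f_Z)\cong h_\p(R)\neq0$. Thus $Z(\cD_Z)=Z$. This also shows that $Z$ is the set of primes $\p$ such that $h_\p$ does not vanish on $\cD_Z$, so both assignments preserve inclusions.
\end{proof}
\end{thm}

\begin{cor}\label{Consequences}
    Let $R$ be a sparse $\bE_4$-ring, for instance $\MU$ or $\BP$.
    \begin{enumerate}
        \item The smashing subcategories of $\cD(R)$ form a spatial frame.
        \item The thick subcategories of compact $R$-modules are in bijection with the Thomason subsets of $\Spech(R_*)$.
    \end{enumerate}
\begin{proof}
    (1) Thomason subsets are closed under arbitrary unions and finite intersections, so they are the open sets of a topology.

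    \noindent(2) By \cite{NeeK}, thick subcategories of compact objects correspond bijectively to localizing subcategories generated by compact objects. By Theorem~\ref{Main}, the latter are the subcategories $\cD_Z$.
\end{proof}
\end{cor}

\section{Towards periodicity}\label{Sec4}
The proof of Proposition~\ref{Approx} depends on the grading of the homotopy ring. Nevertheless, Theorem~\ref{Main} also applies to periodic theories, since sparseness leaves room for one more generator, which can then be inverted.

\begin{prop}\label{Invert}
    Let $R$ be a sparse $\bE_\infty$-ring and $u\in R_*$ a homogeneous element. Then the telescope conjecture holds in $\cD(R[u^{-1}])$, and its smashing subcategories are in bijection with the Thomason subsets of $\Spech(R_*[u^{-1}])$.
\begin{proof}
    The category $\cD(R[u^{-1}])$ is the smashing localization of $\cD(R)$ with kernel $\cD_{V(u)}$. Composing localizations, we see that $\cL'\mapsto\{Y\mid Y[u^{-1}]\in\cL'\}$ is a bijection from its smashing subcategories to those of $\cD(R)$ which contain $\cD_{V(u)}$. By Theorem~\ref{Main}, the latter are the $\cD_Z$ with $Z\supseteq V(u)$. The corresponding subcategory $\cL'$ is generated by the compact objects $K(\bg)[u^{-1}]$ with $V(\bg)\subseteq Z$. Finally, $V(I)\cup V(u)=V(uI)$, so $Z\mapsto Z\setminus V(u)$ identifies the Thomason subsets containing $V(u)$ with those of $\Spech(R_*[u^{-1}])$.
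\end{proof}
\end{prop}

Let $\MUP=\bigoplus_{n\in\bZ}\Sigma^{2n}\MU$ be periodic complex cobordism, with its $\bE_\infty$-structure as the Thom spectrum over $\bZ\times\mathrm{BU}$. The ring $\pi_0\MUP$ is the Lazard ring without its grading.

\begin{cor}
    The telescope conjecture holds in $\cD(\MUP)$, and its smashing subcategories are in bijection with the Thomason subsets of $\Spec(\pi_0\MUP)$.
\begin{proof}
    Let $R=\bigoplus_{n\geq0}\Sigma^{2n}\MU$ be the Thom spectrum over $\bN\times\mathrm{BU}$. It is an $\bE_\infty$-ring with $R_*=(\pi_*\MU)[u]$, where $|u|=2$. Its generators have degrees $2,2,4,6,\ldots$, so it is sparse. Moreover, $R[u^{-1}]\simeq\MUP$ and $R_*[u^{-1}]=(\pi_0\MUP)[u^{\pm1}]$. The homogeneous ideals of this ring correspond to the ideals of $\pi_0\MUP$, so Proposition~\ref{Invert} gives the result.
\end{proof}
\end{cor}

\begin{rem}
    Sparseness is used only to choose $m$ in \eqref{Choice}. We do not know whether Theorem~\ref{Main} holds for every polynomial $\bE_4$-ring. Nor do our results cover $\mathrm{MSO}$, $\mathrm{MSU}$ or $\mathrm{MSp}$ at the prime $2$, where the homotopy rings are not polynomial.
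\end{rem}

\begin{thebibliography}{BHLS23}

\bibitem[BGS26]{BGS} S.~Balchin, J.~O.~G{\'o}mez, and G.~Stevenson, \emph{The importance of being isolated}, arXiv preprint arXiv:2605.19617, 2026.

\bibitem[BF11]{BF} P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proceedings of the London Mathematical Society \textbf{102} (2011), 1161--1185.

\bibitem[BH26]{BH} T.~Barthel and D.~Heard, \emph{A non-spatial frame of smashing ideals}, arXiv preprint arXiv:2609.22371, 2026.

\bibitem[BM13]{BM} M.~Basterra and M.~A.~Mandell, \emph{The multiplication on $BP$}, Journal of Topology \textbf{6} (2013), 285--310.

\bibitem[B{\v S}17]{BS} S.~Bazzoni and J.~{\v S}{\v t}ov{\'i}{\v c}ek, \emph{Smashing localizations of rings of weak global dimension at most one}, Advances in Mathematics \textbf{305} (2017), 351--401.

\bibitem[BIK11]{BIK} D.~Benson, S.~B.~Iyengar, and H.~Krause, \emph{Stratifying triangulated categories}, Journal of Topology \textbf{4} (2011), 641--666.

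\bibitem[Bou79]{Bou} A.~K.~Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979), 257--281.

\bibitem[BHLS23]{BHLS} R.~Burklund, J.~Hahn, I.~Levy, and T.~M.~Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv preprint arXiv:2310.17459, 2023.

\bibitem[Coq04]{Coq} T.~Coquand, \emph{Sur un th{\'e}or{\`e}me de Kronecker concernant les vari{\'e}t{\'e}s alg{\'e}briques}, Comptes Rendus Math{\'e}matique \textbf{338} (2004), 291--294.

\bibitem[DS16]{DS} I.~Dell'Ambrogio and D.~Stanley, \emph{Affine weakly regular tensor triangulated categories}, Pacific Journal of Mathematics \textbf{285} (2016), 93--109.

\bibitem[DP08]{DP} W.~G.~Dwyer and J.~H.~Palmieri, \emph{The Bousfield lattice for truncated polynomial algebras}, Homology, Homotopy and Applications \textbf{10} (2008), 413--436.

\bibitem[GM95]{GM} J.~P.~C.~Greenlees and J.~P.~May, \emph{Completions in algebra and topology}, Handbook of algebraic topology, North-Holland, 1995, pp.~255--276.

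\bibitem[HHR16]{HHR} M.~A.~Hill, M.~J.~Hopkins, and D.~C.~Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Annals of Mathematics \textbf{184} (2016), 1--262.

\bibitem[Hov95]{Hov} M.~Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, The {\v C}ech centennial, Contemporary Mathematics, vol.~181, American Mathematical Society, 1995, pp.~225--250.

\bibitem[HPS97]{HPS} M.~Hovey, J.~H.~Palmieri, and N.~P.~Strickland, \emph{Axiomatic stable homotopy theory}, Memoirs of the American Mathematical Society \textbf{128} (1997), no.~610.

\bibitem[Hrb23]{Hrb} M.~Hrbek, \emph{Telescope conjecture via homological residue fields with applications to schemes}, arXiv preprint arXiv:2311.00601, 2023.

\bibitem[HHZ24]{HHZ} M.~Hrbek, J.~Hu, and R.~Zhu, \emph{Gluing compactly generated t-structures over stalks of affine schemes}, Israel Journal of Mathematics \textbf{262} (2024).

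\bibitem[Kel94]{Kel} B.~Keller, \emph{A remark on the generalized smashing conjecture}, Manuscripta Mathematica \textbf{84} (1994), 193--198.

\bibitem[Kra00]{Kra} H.~Krause, \emph{Smashing subcategories and the telescope conjecture -- an algebraic approach}, Inventiones Mathematicae \textbf{139} (2000), 99--133.

\bibitem[Lia26]{Lia} J.~Liang, \emph{Generalized telescope conjecture}, arXiv preprint arXiv:2609.03375, 2026.

\bibitem[Lur15]{Rot} J.~Lurie, \emph{Rotation invariance in algebraic $K$-theory}, preprint, 2015.

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, preprint, 2017.

\bibitem[Lyu93]{Lyu} G.~Lyubeznik, \emph{Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra)}, Inventiones Mathematicae \textbf{113} (1993), 41--55.

\bibitem[Man12]{Man} M.~A.~Mandell, \emph{The smash product for derived categories in stable homotopy theory}, Advances in Mathematics \textbf{230} (2012), 1531--1556.

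\bibitem[Mat86]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Nee92a]{Nee} A.~Neeman, \emph{The chromatic tower for $D(R)$}, with an appendix by M.~B{\"o}kstedt, Topology \textbf{31} (1992), 519--532.

\bibitem[Nee92b]{NeeK} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Annales Scientifiques de l'{\'E}cole Normale Sup{\'e}rieure \textbf{25} (1992), 547--566.

\bibitem[Rav84]{Rav} D.~C.~Ravenel, \emph{Localization with respect to certain periodic homology theories}, American Journal of Mathematics \textbf{106} (1984), 351--414.

\bibitem[Sto68]{Sto} R.~E.~Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

\bibitem[Str99]{Str} N.~P.~Strickland, \emph{Products on $MU$-modules}, Transactions of the American Mathematical Society \textbf{351} (1999), 2569--2606.

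\end{thebibliography}
\end{document}
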